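# The approximability of maximum stable matching with ties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one polynomial-time algorithm for maximum stable matching with ties and incomplete lists whose approximation ratio is optimal under every restriction on the lengths of the ties. The optimal ratio always equals the integrality gap of the standard linear relaxation. The lower bound is a reduction from ordinary Unique Games, with no expansion assumption. With the recent Unique Games Theorem, it shows that it is NP-hard to beat the ratio $3/2$ in general, the ratio $1+1/\mathrm e$ for one-sided ties, and the known ratios for ties of every bounded length. When the ties on just one side have length at most $L\ge3$, we obtain the new ratio $3/2-1/(4L)$ and show that it is optimal.

## 1. Introduction

An *instance* $I$ is a simple bipartite graph with men $A$, women $B$ and edges $E\neq\emptyset$. Each agent $w$ has a weak order $\succeq_w$ on its set $E(w)$ of incident edges. The indifference classes are called *ties*, and an edge is *untied* at $w$ if its class is a singleton. An edge *blocks* a matching if each endpoint is unmatched or strictly prefers it to its matching edge. A matching is *stable* if no edge blocks it. MAX-SMTI asks for a stable matching of maximum size, denoted $\mathrm{OPT}(I)$. It is NP-hard [12].

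For $x\in\mathbb R_{\ge0}^E$, write $x(F)=\sum_{e\in F}x_e$ and $|x|=x(E)$, and put
$$\ell_w(e)=x(\{f\in E(w): f\succ_w e\}),\qquad r_w(e)=x(\{f\in E(w): f\succeq_w e\}).$$
The standard relaxation maximizes $|x|$ subject to $x\ge 0$ and
$$x(E(w))\le1\quad\text{for all }w,\qquad r_a(e)+r_b(e)\ge1+x_e\quad\text{for all }e=ab. \tag{1}$$
Its value is $\mathrm{LP}(I)\ge \mathrm{OPT}(I)$.

### Previous results

The best known ratio is $3/2$, due to McDermid [21], with faster algorithms by Paluch [23] and Király [16]. Csáji [2] obtains the same ratio for a wide range of generalizations. When only one side has ties, Lam and Plaxton obtain $1+1/\mathrm e$ [19], and $1+(1-1/L)^L$ if the ties have length at most $L$ [20]. For ties of length at most $L$ on both sides, Koenemann, Pashkovich and Tofigzade obtain $(3L-2)/(2L-1)$ [17]. These ratios match integrality gap examples of Iwama, Miyazaki and Yanagisawa [13].

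The best lower bounds from Khot's Unique Games Conjecture [14] were $4/3$ in general [25] and $5/4$ for one-sided ties [9]. They are tight for ties of length two [1, 20]. Dudycz, Manurangsi and Marcinkowski [7] proved the lower bound $3/2$ for unbounded ties. Their proof assumes either the Small Set Expansion Hypothesis or a strengthening of the Unique Games Conjecture with an expansion condition. Neither is known to follow from the ordinary conjecture.

A proof of the ordinary conjecture appeared in a recent preprint [22]. We use it only as a black box, to pass from hardness under Unique Games to NP-hardness. Our algorithm and our reduction do not depend on it.

### New results

A *$K$-fold extension* of $I$ is an instance built as follows.

1. Make $K$ copies of each agent.
2. Replace each edge $e=ab$ by a perfect matching between the copies of $a$ and the copies of $b$. These *base edges of type $e$* are ranked as $e$ was.
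3. Add any further edges, anywhere in the lists, each untied at both ends.

A nonempty class $\mathcal C$ of instances is *closed* if it contains all extensions of its members. Bounds on the men's and women's tie lengths define closed classes. So do bounds on the number of nontrivial ties in a list, or on the fraction of agents who have one. Put
$$\gamma(\mathcal C)=\sup_{I\in\mathcal C}\ \mathrm{LP}(I)/\mathrm{OPT}(I).$$

**Theorem 1.** There is a deterministic polynomial-time algorithm, returning a stable matching $M$, such that the following holds for every closed class $\mathcal C$.

(a) On every $I\in\mathcal C$, we have $|M|\ge \mathrm{LP}(I)/\gamma(\mathcal C)$.

(b) For every constant $1\le\alpha<\gamma(\mathcal C)$, it is NP-hard to approximate MAX-SMTI on $\mathcal C$ within a factor $\alpha$.

The algorithm solves (1) and runs Gale–Shapley once. It does not depend on $\mathcal C$.

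**Theorem 2.** In each row below, the threshold is achievable in polynomial time and every smaller constant ratio is NP-hard. The first two columns bound the tie lengths, and $L\ge2$ is an integer.

| Men | Women | Threshold | Previous ratio | Previous bound from Unique Games |
|---|---|---|---|---|
| $\infty$ | $\infty$ | $3/2$ | same | $4/3$ |
| $1$ | $\infty$ | $1+1/\mathrm e$ | same | $5/4$ |
| $L$ | $L$ | $\frac{3L-2}{2L-1}$ | same | $4/3$ |
| $1$ | $L$ | $1+(1-\frac1L)^L$ | same | $5/4$ |
| $L\ge3$ | $L'$, with $L<L'\le\infty$ | $\frac32-\frac1{4L}$ | $\frac32-\frac1{4L'-2}$ | $4/3$ |

In particular, unless P = NP, the ratio $3/2$ is optimal for the framework of [2], which contains MAX-SMTI.

### The idea

Integrality gaps have been converted into Unique Games hardness for constraint satisfaction [24] and for covering and packing problems [18]. Stable matching has an additional obstacle: an edge that is added to enforce a constraint can also be used by the matching. Such edges can leave surplus men in one part of the game and surplus women in another, where they never form a blocking pair. An expansion assumption excludes this.

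We exclude it through the preferences. We add edges at many widely separated distance scales and let women prefer shorter ones, somewhat as in stable matchings of point processes [10]. Any matching barely uses some scale. At that scale, the shorter edges move a negligible amount of mass. A local count, using prices computed by our algorithm, then bounds the size of the matching.

The algorithm combines edge duplication [2, 3, 26] with LP-guided priorities, an idea used for one-sided ties in [13, 19].

## 2. The algorithm

Let $n=|A|+|B|$, and let $x$ be a rational solution of (1).

A *price system* for $x$ consists of a matching $M$ and a price $p_w$ for each agent. Partners in $M$ have the same rational price in $[0,1]$. Unmatched men have price $+\infty$, and unmatched women have price $-\infty$. Define the *upper sets*
$$U_a=\{e\in E(a):\ell_a(e)<p_a\},\qquad U_b=\{e\in E(b):\ell_b(e)<1-p_b\}$$
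for $a\in A$ and $b\in B$. We require that
$$e=ab\in U_a\cap U_b\quad\Longrightarrow\quad p_a\le p_b. \tag{2}$$

For every real $\theta$, exactly one member of each pair of $M$ is counted on the left of
$$\#\{a\in A:p_a<\theta\}+\#\{b\in B:p_b\ge\theta\}=|M|. \tag{3}$$

Each upper set is an initial segment of a preference list and a union of ties. Call a man $a$ *active* if $x(U_a)\ge p_a$, and a woman $b$ *active* if $x(U_b)\ge1-p_b$. Active agents have finite prices. A best edge $e$ outside $U_w$ has $\ell_w(e)=x(U_w)$, so
$$U_w\ne E(w)\quad\Longrightarrow\quad w\text{ is active}. \tag{4}$$

**Proposition 3.** Given $x$, one can compute in polynomial time a price system for $x$ whose matching is stable.

*Proof.* The *breakpoints* are $0$, $1$, and the numbers $\ell_a(e)$, $r_a(e)$ and $1-\ell_b(e)$ for $e=ab\in E$. Form a grid $\Gamma$ from the breakpoints by adding $n$ equally spaced points strictly between each two consecutive ones.

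Replace each edge $e=ab$ by parallel copies $(e,\theta)$, for $\theta\in\Gamma$, with costs
$$c_a(e,\theta)=\max\{\theta,\ell_a(e)\},\qquad c_b(e,\theta)=\max\{1-\theta,\ell_b(e)\}.$$
Each agent ranks its copies by increasing cost. Equal costs are ordered by the original preferences, and then arbitrarily. Compute a stable matching $M'$ of this strict instance with the Gale–Shapley algorithm [8], which works unchanged with parallel edges. Let $M$ be its projection to $E$.

*Stability.* Suppose that $e=ab$ blocks $M$, and put $\theta=r_a(e)$. By (1), $c_w(e,\theta)\le r_w(e)$ at both endpoints $w$. If $w$ is matched by $f\prec_w e$, every copy of $f$ costs $w$ at least $\ell_w(f)\ge r_w(e)$. Hence $(e,\theta)$ blocks $M'$, a contradiction.

*Prices.* For a matched agent $w$, let $\theta_w$ be the grid value of its edge in $M'$. Since $|M'|<n$, we can choose an unused grid point strictly between each two consecutive breakpoints. Call these points *separators*. Let $p_w$ be the unique breakpoint reachable from $\theta_w$ without crossing a separator. Rounding $\theta_w$ to $p_w$ preserves every weak inequality with a breakpoint.

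Let $e=ab\in U_a\cap U_b$. By the last observation, $\ell_a(e)<\theta_a$ if $a$ is matched, and $\ell_b(e)<1-\theta_b$ if $b$ is matched. If $a$ were unmatched, $(e,1)$ would block $M'$. If $b$ were unmatched, $(e,0)$ would block $M'$. So both are matched.

If $p_a>p_b$, some separator $\theta$ satisfies $\theta_b<\theta<\theta_a$. Then $c_a(e,\theta)<\theta_a$ and $c_b(e,\theta)<1-\theta_b$. The present costs of $a$ and $b$ are at least $\theta_a$ and $1-\theta_b$, so $(e,\theta)$ blocks $M'$. This contradiction proves (2). ∎

The algorithm of Theorem 1 applies Proposition 3 to an optimal solution of (1).

## 3. The reduction

A *unique game* $G$ with alphabet $[R]$ is a nonempty multiset of constraints $c=(u_c,u'_c,\pi_c)$. Here $u_c$ is a left vertex, $u'_c$ is a right vertex, and $\pi_c$ is a permutation of $[R]$. A labeling $\lambda$ satisfies $c$ if $\pi_c(\lambda(u_c))=\lambda(u'_c)$. The largest fraction of constraints satisfied by a labeling is $\mathrm{val}(G)$. A random labeling shows that $\mathrm{val}(G)\ge1/R$.

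**Unique Games Theorem** [22]. For all $\zeta,\delta\in(0,1/2)$ there is an $R$ such that it is NP-hard to distinguish $\mathrm{val}(G)\ge1-\zeta$ from $\mathrm{val}(G)\le\delta$ for games with alphabet $[R]$.

Our main technical result turns any price system into a reduction.

**Theorem 4.** Fix an instance $I$, a rational solution $x$ of (1), a price system $(M,p)$ for $x$, and $\varepsilon>0$. There are $\zeta,\delta\in(0,1/2)$ and a map from unique games $G$ to extensions $H$ of $I$ with the following properties. The map runs in deterministic polynomial time for each fixed alphabet. If $H$ is $K$-fold, then:

(i) $\mathrm{LP}(H)\ge |x|K$;

(ii) if $\mathrm{val}(G)\ge1-\zeta$, then $\mathrm{OPT}(H)\ge(|x|-\varepsilon)K$;

(iii) if $\mathrm{val}(G)\le\delta$, then $\mathrm{OPT}(H)\le(|M|+\varepsilon)K$.

*Proof of Theorem 1 from Theorem 4.* Let $I\in\mathcal C$, let $x$ be optimal, and let $(M,p)$ be the output of the algorithm. Every resulting $H$ lies in $\mathcal C$.

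For (a), take the game with two vertices whose constraints are the $R$ cyclic shifts, where $R\ge1/\delta$. Its value is $1/R$. Parts (i) and (iii) give $\gamma(\mathcal C)\ge|x|/(|M|+\varepsilon)$. Now let $\varepsilon\to0$.

For (b), choose $I$ with $\mathrm{LP}(I)>\alpha\,\mathrm{OPT}(I)$. Since $|M|\le\mathrm{OPT}(I)$, we have $|x|-\varepsilon>\alpha(|M|+\varepsilon)$ for small $\varepsilon$. An $\alpha$-approximation then distinguishes case (ii) from case (iii). ∎

We prove Theorem 4 in the rest of this section and in Sections 4 and 5.

### 3.1 Two tools

A *network* of degree $D$ consists of a finite set $V$ and a multiset of arcs $(v,v',\pi)$, where $\pi$ is a permutation of $[R]$. Each vertex has $D$ outgoing arcs, and the multiset is invariant under the reversal $(v,v',\pi)\mapsto(v',v,\pi^{-1})$. A labeling $\lambda$ satisfies an arc if $\pi(\lambda(v))=\lambda(v')$.

The first tool is a standard degree reduction by expanders, as in [4]. It matters that $D$ does not depend on $\zeta$ or $R$.

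**Lemma 5.** For every $\delta>0$ there are $D$ and a polynomial-time map from unique games $G$ to networks of degree $D$ over the same alphabet, such that:

(a) if $\mathrm{val}(G)\ge1-\zeta$, some labeling violates at most a $2\zeta$ fraction of the arcs;

(b) if $\mathrm{val}(G)\le\delta$, then for any two labelings $\lambda,\lambda'$, at most a $3\delta$ fraction of the arcs have $\pi(\lambda(v))=\lambda'(v')$.

*Proof.* Powers of explicit expanders with loops give a constant $D_0=D_0(\delta)$ with the following property. For every $m$, one can construct in polynomial time a $D_0$-regular undirected multigraph on $m$ vertices whose walk matrix is within $\delta$, in operator norm, of the matrix with all entries $1/m$.

Let $V$ be the set of constraint occurrences of $G$. Put such a graph on each group of constraints with a common left vertex, using arcs $(c,c',\mathrm{id})$. Do the same for each group with a common right vertex, using arcs $(c,c',\pi_{c'}^{-1}\pi_c)$. The arcs of the network are the walks consisting of a left step, a right step and a left step, with their permutations composed. Thus $D=D_0^3$.

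For (a), label $c$ with the label of $u_c$ in an optimal labeling of $G$. All left steps are satisfied. A right step $(c,c')$ is satisfied whenever both $c$ and $c'$ are.

For (b), give the functions on $V\times[R]$ the inner product $\mathbb E_c\sum_i\varphi(c,i)\varphi'(c,i)$. Let $S_1,S_2$ be the self-adjoint averaging operators of the left and right steps. Let $\bar S_1,\bar S_2$ be the corresponding operators that average over the whole group, so that $\|S_i-\bar S_i\|\le\delta$.

Let $\varphi,\varphi'$ be the indicator functions of $\lambda,\lambda'$, which are unit vectors, and put $\psi=S_1\varphi'$. The fraction in (b) is
$$\langle S_1\varphi,S_2\psi\rangle\le\langle\bar S_1\varphi,\bar S_2\psi\rangle+2\delta.$$
There are probability distributions $\mu_u$ on $[R]$, one for each vertex of $G$, with $\bar S_1\varphi(c,i)=\mu_{u_c}(i)$ and $\bar S_2\psi(c,i)=\mu_{u'_c}(\pi_c(i))$. So the last inner product is the expected value of a random labeling of $G$, and is at most $\delta$. ∎

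For the second tool, let $\Omega$ be a finite set with the uniform measure. Write $f=\sum_{S\subseteq[R]}f_S$ for the orthogonal (Efron–Stein) decomposition of $f:\Omega^R\to\mathbb R$, and put
$$\mathrm{Inf}_i^{\le d}(f)=\sum_{S\ni i,\ |S|\le d}\|f_S\|_2^2 .$$
This quantity is convex in $f$. If $0\le f\le1$, each of these influences is at most $1$ and their sum is at most $d$.

**Theorem 6** (Dinur, Mossel and Regev [5, Theorem 3.1], building on [6]). Let $T$ be a symmetric, irreducible, aperiodic stochastic matrix on $\Omega$, and let $\eta>0$. There are $\kappa,\tau\in(0,1)$ and $d\in\mathbb N$ with the following property. For every $R$ and all $f,g:\Omega^R\to[0,1]$,
$$\mathbb Ef\ge\eta,\quad \mathbb Eg\ge\eta,\quad\max_i\mathrm{Inf}^{\le d}_i(f)<\tau\quad\Longrightarrow\quad\langle f,T^{\otimes R}g\rangle\ge\kappa.$$

One may take $\kappa$ to be half of the positive Gaussian lower bound in [5] for two means equal to $\eta$.

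### 3.2 Parameters

Choose the constants in the following order.

1. Choose an integer $k\ge2$ such that $\eta=1/k$ satisfies $6n^4\eta\le\varepsilon$.
2. Choose an integer $N\ge k$ such that all $Nx_e$ and all finite $Np_w$ are integers. Put $\Omega=\{1,\dots,N\}$.
3. Let $T$ be the walk on the path $\Omega$ that moves to each neighbor with probability $1/3$ and otherwise stays. Take $\kappa,\tau,d$ from Theorem 6.
4. Choose $\delta\in(0,1/2)$ with $12d\delta/\tau^2\le\eta$ and $(2/3)^{1/\delta}\le\kappa\eta$. Take $D$ from Lemma 5.
5. Put $t_0=1$ and $t_j=2t_{j-1}D^{2t_{j-1}}/\eta^2$ for $j=1,\dots,k$.
6. Put $\zeta=\eta/(4t_kD^{2t_k})$.

### 3.3 Representing $x$ by permutations

For each agent $w$, choose disjoint intervals $\Omega_{w,e}\subseteq\Omega$ of sizes $Nx_e$, for $e\in E(w)$. Place them consecutively in order of preference, best first. Men start at $1$ and go up. Women start at $N$ and go down. Let
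$$\Omega^-_{w,e}=\Omega\setminus\bigcup_{f\succeq_w e}\Omega_{w,f}.$$
For $e=ab$, constraint (1) says that $|\Omega^-_{a,e}|+|\Omega^-_{b,e}|\le N-Nx_e$. We can therefore choose a permutation $\sigma_e$ of $\Omega$ with
$$\sigma_e(\Omega_{a,e})=\Omega_{b,e},\qquad \sigma_e(\Omega^-_{a,e})\cap\Omega^-_{b,e}=\emptyset. \tag{5}$$
We let $\sigma_e$ act on $\Omega^R$ coordinatewise.

### 3.4 The instance $H$

Apply Lemma 5 to $G$, and let $P$ be the walk matrix of the network on $V$. Put $Z=V\times\Omega^R$ and $K=|Z|$. We call $v$ the *block* of $(v,y)\in Z$.

For $y\in\Omega^R$, define $\pi y$ by $(\pi y)_{\pi(i)}=y_i$. Let $Q$ be the walk on $Z$ that chooses a random arc $(v,v',\pi)$ out of $v$ and moves from $(v,y)$ to $(v',\pi y)$. Let $\mathcal T$ be the walk that fixes $v$ and applies $T^{\otimes R}$ to $y$. The matrices $P$, $Q$ and $\mathcal T$ are symmetric and stochastic. Put
$$W_j=Q^{t_j}\,\mathcal T\,Q^{t_j}\qquad(j=1,\dots,k).$$

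The agents of $H$ are the pairs $(w,z)$ with $w\in A\cup B$ and $z\in Z$. There are two kinds of edges.

* **Base edges.** For each $e=ab\in E$ and $(v,y)\in Z$, join $(a,(v,y))$ to $(b,(v,\sigma_ey))$.
* **Cross edges.** Let $a\in A$ and $b\in B$ be active, not necessarily adjacent, with $p_a\ge p_b$. Join $(a,z)$ to $(b,z')$ if $W_j(z,z')>0$ for some $j$, unless a base edge already joins them. The least such $j$ is the *scale* of the edge.

A copy of $w$ ranks its base edges as $w$ does. Its cross edges are untied. They come after the base edges with types in $U_w$ and before all other base edges. They are ordered as follows.

* A man prefers cross edges to copies of women with higher price.
* A woman prefers cross edges of smaller scale.

All remaining comparisons between cross edges are strict and arbitrary.

Thus $H$ is a $K$-fold extension of $I$, computable in polynomial time for fixed $R$.

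*Proof of Theorem 4(i).* Give weight $x_e$ to every base edge of type $e$, and weight zero to every cross edge. The constraints for agents and base edges are inherited from $I$. The constraint for a cross edge holds because $x(U_a)+x(U_b)\ge p_a+1-p_b\ge1$. ∎

## 4. Completeness

**Lemma 7.** If every edge blocking a matching $M_0$ is incident with a set $S$ of agents, then there is a stable matching of size at least $|M_0|-|S|$.

*Proof.* Delete the agents of $S$ and their partners. The remaining matching is stable in the remaining instance and has size at least $|M_0|-|S|$. It suffices to show that an agent can be added back, and stability restored, without decreasing the size.

By symmetry, suppose that the new agent is a man. We maintain an unmatched man who belongs to every blocking edge. While he has a blocking edge, he takes a most preferred one. He then belongs to no blocking edge. If the woman had no partner, the matching is now stable. Otherwise her former partner becomes the distinguished man.

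In each step one woman strictly improves and no woman gets worse, so the process ends. The size never decreases. ∎

*Proof of Theorem 4(ii).* Let $\lambda$ violate at most a $2\zeta$ fraction of the arcs. Call a block *bad* if some walk of length $2t_k$ from it uses a violated arc. A random walk of this length from a uniform block uses such an arc with probability at most $4t_k\zeta$. From a bad block, the probability is at least $D^{-2t_k}$. Hence at most an $\eta$ fraction of the blocks are bad.

For $z=(v,y)$, put $\omega(z)=y_{\lambda(v)}$. A step of $Q$ along a satisfied arc preserves $\omega$, and a step of $\mathcal T$ changes it by at most one. So, if the block of $z$ is not bad,
$$W_j(z,z')>0\quad\Longrightarrow\quad|\omega(z)-\omega(z')|\le1. \tag{6}$$

Match $(w,z)$ by its base edge of type $e$ exactly when $\omega(z)\in\Omega_{w,e}$. By the first part of (5), this defines a matching $M_0$ of size $|x|K$. By the second part, no base edge blocks it.

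Suppose that a cross edge from $(a,z)$ to $(b,z')$ blocks $M_0$. Then neither endpoint is matched by an edge whose type is in its upper set. Since $a$ and $b$ are active, the placement of the intervals gives
$$\omega(z)>Nx(U_a)\ge Np_a\ge Np_b\ge N-Nx(U_b)\ge\omega(z').$$
By (6), either the block of $z$ is bad or $\omega(z)=Np_a+1$. At most $n(\eta+1/N)K\le\varepsilon K$ men satisfy one of these conditions. Lemma 7 finishes the proof. ∎

## 5. Soundness

Assume that $\mathrm{val}(G)\le\delta$. In particular, $R\ge1/\delta$. Norms and inner products in this section use uniform probability measures.

For a scale $j$ and a block $v$, define a probability measure on $Z$ by
$$\rho^j_v(X)=N^{-R}\sum_{(v',y)\in X}P^{t_j}(v,v').$$
It measures the density of $X$ near $v$ at scale $j$. Note that $\mathbb E_v\,\rho^j_v(X)=|X|/K$.

The first lemma says that two sets with almost no connections are rarely dense in the same place. Its influence decoding follows the usual argument [15].

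**Lemma 8 (local mixing).** Let $X,Y\subseteq Z$. Suppose that for each $z\in X$ there is at most one $z'\in Y$ with $W_j(z,z')>0$. Then at most a $2\eta$ fraction of the blocks satisfy both $\rho_v^j(X)\ge\eta$ and $\rho_v^j(Y)\ge\eta$.

*Proof.* Put $f=Q^{t_j}1_X$ and $g=Q^{t_j}1_Y$. Write $f_v=f(v,\cdot)$, and similarly for other functions. Then $\mathbb Ef_v=\rho_v^j(X)$ and $\mathbb Eg_v=\rho_v^j(Y)$.

Let $\mu$ be the fraction of blocks $v$ that have a coordinate $\lambda(v)$ with $\mathrm{Inf}^{\le d}_{\lambda(v)}(f_v)\ge\tau$. Define $\lambda$ arbitrarily on the other blocks. We have $f=Qh$, where $h=Q^{t_j-1}1_X$ takes values in $[0,1]$. For each block counted by $\mu$, convexity gives
$$\mathbb E_{(v,v',\pi)}\ \mathrm{Inf}^{\le d}_{\pi(\lambda(v))}(h_{v'})\ge\tau,$$
where the average is over the arcs out of $v$. So this influence is at least $\tau/2$ for at least a $\tau/2$ fraction of these arcs.

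Each $h_{v'}$ has at most $2d/\tau$ coordinates with influence at least $\tau/2$. Choose $\lambda'(v')$ uniformly among them, or arbitrarily if there are none. The expected fraction of arcs with $\pi(\lambda(v))=\lambda'(v')$ is at least $\mu\tau^2/(4d)$. Lemma 5(b) gives $\mu\le12d\delta/\tau^2\le\eta$.

Every entry of $W_j$ is a convex combination of entries of $\mathcal T$, and so is at most $(2/3)^R$. The hypothesis therefore gives
$$\mathbb E_v\langle f_v,T^{\otimes R}g_v\rangle=\langle1_X,W_j1_Y\rangle\le(2/3)^R\le\kappa\eta.$$
All terms on the left are nonnegative. By Theorem 6, at most an $\eta$ fraction of the blocks have both means at least $\eta$ and all low-degree influences of $f_v$ below $\tau$. Adding $\mu$ proves the lemma. ∎

The second lemma says that edges of smaller scale barely move mass at scale $j$.

**Lemma 9 (local balance).** Let $F$ be a matching in $H$ between copies of $a$ and copies of $b$. Suppose that it consists of base edges and cross edges of scale less than $j$. Let $X,X'\subseteq Z$ index its men and its women, respectively. Then
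$$\mathbb E_v\,|\rho^j_v(X)-\rho^j_v(X')|\le\eta.$$

*Proof.* Put $s=t_{j-1}$ and $t=t_j$. Let $\phi(v,v')$ be $N^{-R}$ times the number of edges of $F$ with the man in block $v$ and the woman in block $v'$. Then $\phi\le1$ and $\sum_{v,v'}\phi(v,v')\le|V|$.

If $\phi(v,v')>0$, a walk of even length at most $2s$ joins $v$ to $v'$. By backtracking, it can be extended to length exactly $2s$. Hence
$$\phi(v,v')\le D^{2s}P^{2s}(v,v').$$

Put $h(v)=\sum_{v'}(\phi(v,v')-\phi(v',v))$. Then $\rho_v^j(X)-\rho_v^j(X')=(P^th)(v)$. Let $\xi:V\to\mathbb R$ have $\|\xi\|_2=1$, and put $\psi=P^t\xi$. By Cauchy–Schwarz,
$$
\begin{aligned}
\langle P^th,\xi\rangle^2
&=\Big(\frac1{|V|}\sum_{v,v'}\phi(v,v')\big(\psi(v)-\psi(v')\big)\Big)^2\\
&\le\frac{D^{2s}}{|V|}\sum_{v,v'}P^{2s}(v,v')\big(\psi(v)-\psi(v')\big)^2\\
&=2D^{2s}\,\big\langle\xi,(P^{2t}-P^{2t+2s})\xi\big\rangle .
\end{aligned}
$$
The eigenvalues $u$ of $P^2$ lie in $[0,1]$, where $u^t(1-u^s)\le s\,u^t(1-u)\le s/t$. So the last expression is at most $2D^{2s}s/t=\eta^2$. Therefore $\|P^th\|_1\le\|P^th\|_2\le\eta$. ∎

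*Proof of Theorem 4(iii).* Let $M^*$ be a stable matching of $H$. Among the $k=1/\eta$ scales, choose a scale $j$ used by at most $n\eta K$ edges of $M^*$. Write $\rho_v=\rho^j_v$.

We identify a set of copies of one agent with a subset of $Z$. Divide the matched copies of each woman $b$ into three kinds.

* A *near* copy is matched by a base edge with type in $U_b$, or by a cross edge of scale less than $j$.
* A *middle* copy is matched by a cross edge of scale $j$. These copies form the set $J_b$.
* A *low* copy is matched by a cross edge of scale greater than $j$, or by a base edge with type outside $U_b$. These copies form the set $Y_b$.

Let $X_{ab}$ be the set of copies of $a$ matched to near copies of $b$, and let $X'_{ab}$ be the set of their partners. Put $\Delta_{ab}(v)=|\rho_v(X_{ab})-\rho_v(X'_{ab})|$. By Lemma 9, $\mathbb E_v\Delta_{ab}(v)\le\eta$.

**Step 1: consequences of stability.** Suppose that $p_a>p_b$ and $X_{ab}\neq\emptyset$. By (2), each man of $X_{ab}$ is matched either by a base edge with type outside $U_a$, or by a cross edge to a copy of $b$. In both cases $a$ is active, by (4) or by construction. In both cases the man strictly prefers every cross edge to a copy of a woman with price greater than $p_b$.

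Similarly, if $Y_{b'}\ne\emptyset$, then $b'$ is active. Each woman of $Y_{b'}$ strictly prefers every cross edge of scale at most $j$ to her matching edge.

Now let $p_b<p_{b'}\le p_a$. Suppose that $z\in X_{ab}$ and $z'\in Y_{b'}$ satisfy $W_j(z,z')>0$. Then $(a,z)$ and $(b',z')$ must be joined by a base edge. Otherwise a cross edge of scale at most $j$ would join them, and it would block $M^*$. The base edges between copies of $a$ and copies of $b'$ form a matching. So Lemma 8 applies to $X_{ab}$ and $Y_{b'}$.

Call $v$ *exceptional* if $\rho_v(X_{ab})\ge\eta$ and $\rho_v(Y_{b'})\ge\eta$ for some triple with $p_b<p_{b'}\le p_a$. At most a $2n^3\eta$ fraction of the blocks are exceptional.

**Step 2: a local threshold.** Fix a block $v$ that is not exceptional, and let
$$\theta=\min\{p_{b'}:\rho_v(Y_{b'})\ge\eta\}.$$
Put $\theta=2$ if this set is empty. In either case $\theta$ is finite. We claim that
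$$p_b<\theta\le p_a\quad\Longrightarrow\quad\rho_v(X_{ab})<\eta. \tag{7}$$
If $\theta=2$, then $a$ is not active, so $X_{ab}$ is empty by Step 1. Otherwise (7) holds because $v$ is not exceptional.

**Step 3: counting matched women.** Let $m(v)$ be the sum, over $b\in B$, of the $\rho_v$-measure of the matched copies of $b$. A woman with $p_b\ge\theta$ contributes at most $1$. A woman with $p_b<\theta$ has $\rho_v(Y_b)<\eta$, so she contributes at most
$$\eta+\rho_v(J_b)+\sum_a\big(\rho_v(X_{ab})+\Delta_{ab}(v)\big).$$
For fixed $a$, the sets $X_{ab}$ are disjoint, so $\sum_b\rho_v(X_{ab})\le1$. Use this bound when $p_a<\theta$, and use (7) when $p_a\ge\theta$. This gives
$$m(v)\le\#\{b:p_b\ge\theta\}+\#\{a:p_a<\theta\}+n\eta+n^2\eta+\sum_b\rho_v(J_b)+\sum_{a,b}\Delta_{ab}(v).$$
By (3), the first two terms add up to $|M|$, whatever the value of $\theta$.

For exceptional blocks, use $m(v)\le n$. Averaging over $v$, we obtain
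$$\frac{|M^*|}{K}=\mathbb E_v\,m(v)\le|M|+2n\eta+2n^2\eta+2n^4\eta\le|M|+\varepsilon .\qquad∎$$

This completes the proofs of Theorems 4 and 1.

## 6. Evaluating the thresholds

We now prove Theorem 2. The algorithms for the first four rows are those of [21], [19], [17] and [20], respectively. By Theorem 1, it remains to bound the integrality gap from below in every row, and from above in the last row.

### 6.1 Lower bounds

Take a *core* instance on the complete bipartite graph $K_{m,m}$, with a solution $x$ of (1). Give every core agent a new private neighbor, ranked last and untied.

Every stable matching matches the core perfectly to itself. Otherwise some core man and some core woman would both lack core partners, and their edge would block. Hence $\mathrm{OPT}=m$. Giving the private edge at $w$ the weight $1-x(E(w))$ yields a solution of (1) with value $2m-|x|$. So the gap is at least
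$$2-|x|/m.$$

We use three cores. The first two give the known gap bounds of [13].

**Ties of length $L$ on both sides.** Take $m=L$, and let every agent tie all its core edges. Put $x_e=1/(2L-1)$. Then $r_a(e)+r_b(e)=1+x_e$, and the gap is at least $(3L-2)/(2L-1)$.

**One-sided ties.** Take $m=L$ and $s=1-1/L$. Every man ranks $b_1\succ\dots\succ b_L$, and every woman ties all the men. Give each edge $e$ at $b_i$ the weight $s^{i-1}/L$. Then $r_a(e)-x_e=1-s^{i-1}$ and $r_{b_i}(e)=s^{i-1}$, so (1) holds. The gap is at least $1+s^L$.

Letting $L\to\infty$ in these two examples gives $3/2$ and $1+1/\mathrm e$.

**Ties of lengths $L$ and $L+1$.** Take two disjoint complete bipartite graphs, in which every agent ties all its edges:

* one with $L+1$ men and $L$ women, with edge weights $1/(2L)$;
* one with $L-1$ men and $L$ women, with edge weights $1/(2L-2)$.

Every edge $e$ has one endpoint of total weight $1/2$ and one of total weight $1/2+x_e$, so (1) holds. Complete the union to $K_{2L,2L}$ with untied edges of weight zero, ranked below the existing edges. These also satisfy (1), since every agent has total weight at least $1/2$. Here $m=2L$ and $|x|=L+1/2$. The gap is at least $3/2-1/(4L)$.

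### 6.2 The new upper bound

**Proposition 10.** Suppose that the men's ties have length at most $L$, where $L\ge3$. Then every price system $(M,p)$ for a solution $x$ of (1) satisfies
$$|x|\le\Big(\frac32-\frac1{4L}\Big)|M|.$$

Together with Proposition 3, this gives the required algorithm and gap bound.

*Proof.* Put $s=1-1/L$ and $\beta(\theta)=(1-\theta)(1-s\theta)$. For $e=ab$ and $0\le\theta\le3/4$, define
$$\psi_e(\theta)=1-\frac{\beta(\theta)}{\max\{r_b(e),\,1-\theta\}}=\max\Big\{1-\frac{\beta(\theta)}{r_b(e)},\ s\theta\Big\}.$$
The first term of the last maximum is omitted if $r_b(e)=0$. Put $\psi_e(\theta)=1$ for $\theta>3/4$, and $\psi_e(-\infty)=0$. Each $\psi_e$ is nondecreasing, with values in $[0,1]$.

Charge each edge $e=ab$ to its endpoints as follows.

* The man pays $x_e(1-\psi_e(p_a))$ if $e\in U_a$, and $x_e$ otherwise.
* The woman pays $x_e\psi_e(p_b)$ if $e\in U_b$, and $x_e$ otherwise.

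By (2), the two payments add up to at least $x_e$. Unmatched agents pay nothing. Let $S_w\ge 0$ be $1$ minus the total payment of $w$. It suffices to show that every pair $ab\in M$ satisfies
$$S_a+S_b\ge\frac12+\frac1{4L}. \tag{8}$$

Let $\theta$ be the price of the pair. If $\theta>3/4$, then $S_a=1-x(E(a)\setminus U_a)\ge\theta$ by (4), and (8) follows.

Now let $\theta\le3/4$, and abbreviate $\beta=\beta(\theta)$ and $\psi_e=\psi_e(\theta)$. We show that $S_b\ge\beta$ and $S_a\ge\theta^2$. This proves (8), because
$$\theta^2+\beta=1-(1+s)\theta(1-\theta)\ge1-\frac{1+s}4=\frac12+\frac1{4L}.$$

*The woman.* We have
$$S_b=1-x(E(b))+\sum_{e\in U_b}x_e(1-\psi_e).$$
Put $m=x(U_b)$. If $m\ge1-\theta$, then $1-\psi_e\ge\beta/m$ for all $e\in U_b$, so $S_b\ge\beta$. Otherwise $U_b=E(b)$ by (4), and $S_b\ge1-m+m\beta\ge\beta$.

*The man.* We may assume that $\theta>0$. We have
$$S_a=1-x(E(a))+\sum_{e\in U_a}x_e\psi_e.$$
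Consider a tie in $U_a$ of total weight $y$, preceded by weight $l$. For each edge $e=ab'$ in it, (1) gives $r_{b'}(e)\ge1-l-y+x_e$. The function $u\mapsto u/(1-l-y+u)$, taken to be $0$ at $u=0$, is concave. Since the tie has at most $L$ edges, Jensen's inequality gives
$$\sum_{e\text{ in the tie}}x_e\psi_e\ \ge\ g(l,y):=y-\frac{\beta y}{1-l-sy}. \tag{9}$$

Put $\Phi(l)=l-\beta l/(1-sl)$. For $0\le l\le\theta$ we have $\Phi(l)\ge\theta l$. We also have
$$\Phi(l)+g(l,y)\ge\Phi(l+y)\qquad\text{if }l+y\le3/4. \tag{10}$$
Indeed, $\Phi(l+y)-\Phi(l)=y-\beta y/\big((1-sl)(1-sl-sy)\big)$, and
$$(1-l-sy)-(1-sl)(1-sl-sy)=l\big(2s-1-s^2(l+y)\big)\ge0.$$
The last inequality holds because $(2s-1)/s^2=1-(L-1)^{-2}\ge3/4$.

By (9), (10) and induction, an initial sequence of ties in $U_a$ with total weight $l\le\theta$ contributes at least $\Phi(l)$ to $S_a$.

If $l=x(U_a)<\theta$, then $U_a=E(a)$ by (4), and $S_a\ge1-l+\theta l\ge\theta^2$.

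Otherwise, let the last tie of $U_a$ have weight $y$ and be preceded by weight $l$. Then $l<\theta\le l+y$. If $y\ge(\theta-l)/s$, the bound $\psi_e\ge s\theta$ gives $S_a\ge\theta l+s\theta y\ge\theta^2$.

In the remaining case, $y$ lies in $[\theta-l,(\theta-l)/s]$, and $S_a\ge\Phi(l)+g(l,y)$. The right side is concave in $y$ on this interval, so it suffices to check the endpoints. At $y=\theta-l$, it is at least $\Phi(\theta)=\theta^2$ by (10). At $y=(\theta-l)/s$, it equals $\Phi(l)+\theta(\theta-l)\ge\theta^2$. ∎

This completes the proof of Theorem 2.

## 7. Scope

Up to exchanging the sides, and apart from strict preferences, Theorem 2 evaluates every pair of tie-length bounds except $(2,L')$ with $L'>2$. Theorem 1 shows that our algorithm is optimal for those pairs too. Section 6 places their thresholds between $11/8$ and $17/12$, but we do not give a closed form.

Theorem 1 does not cover restrictions that forbid the insertion of untied entries. One example is the requirement that ties occur only at the ends of lists, whose one-sided case is settled in [11].
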